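\documentclass[a4paper,11pt]{article}

\usepackage[left=3cm, right=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the claim:}\space}{\hfill $\blacksquare$\par\medskip}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
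\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ab}{\mathrm{ab}}

\title{Simple groups acting on trees\\ with free pro-$p$ open subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a non-abelian free pro-$p$ group of finite rank. We show that $F$ is an open subgroup of a compactly generated simple locally compact group. There are in fact uncountably many such groups, all acting properly and cocompactly on one locally finite tree. They are not linear, and none of their non-trivial elements fixes a half-tree. The proof rests on the representation of the abstract commensurator of $F$ on the germs of homomorphisms from $F$ to $\Qp$. The same tool shows that, in rank at least $3$, the group $F$ and a subgroup of index $p$ have no non-trivial characteristic subgroup in common.
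\end{abstract}

{\footnotesize
\tableofcontents
}

\section{Introduction}
\begin{flushright}
\begin{minipage}[t]{0.42\linewidth}\itshape\small
C'est un beau et vrai symbole pour la libert\'e qu'un arbre!

\hfill\upshape (Victor Hugo, 1848)
\end{minipage}
\end{flushright}

The usual way of proving that a group of tree automorphisms is simple is due to Tits \cite{Tits} and was extended by Banks--Elder--Willis \cite{Banks}. It needs non-trivial elements that fix a half-tree, so the compact open subgroups of the resulting groups are full of direct products. In their study of the Chabauty space of $\Aut(T)$, for $T$ a locally finite tree, Caprace and Radu \cite{CR} suggested looking for new simple groups among the limits of known ones. Behind that suggestion lies a central problem about the class $\mathcal{S}$ of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups: to find out which profinite groups occur as their open subgroups (see \cite{BEW} and \cite{CRW}). This paper deals with its most basic test case: \textit{can a group in $\mathcal S$ have a non-abelian free pro-$p$ group as an open subgroup?}

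The answer is yes, and examples can be found among groups acting on trees. A group is called \textbf{abstractly simple} if it has no non-trivial proper normal subgroup, closed or not.

\begin{theorem}\label{theorem:main}
Let $p$ be a prime and $n \geq 2$. There is a locally finite tree $T$, without vertices of degree $1$, such that $\Aut(T)$ has uncountably many pairwise non-isomorphic closed subgroups $G$ with the following properties.
\begin{enumerate}[(1)]
\item $G$ is abstractly simple.
\item $G$ acts cocompactly on $T$. In particular it is compactly generated.
\item $G$ has an open subgroup isomorphic to the free pro-$p$ group of rank $n$.
\end{enumerate}
\end{theorem}

The question comes from the programme of Barnea--Ershov--Weigel \cite{BEW}, who observed that such a group would have to be a subgroup of the abstract commensurator of the free pro-$p$ group $F$. The closest earlier work is that of Barnea--Ershov--Le~Boudec--Reid--Vannacci--Weigel \cite{BELRVW}. They embed $F$ as an open subgroup in an abstractly simple group, but without obtaining compact generation. They also construct groups in $\mathcal S$ from the commensurator, but only after dividing by a compact normal subgroup, so that what is known to be open there is a quotient of $F$. The class $\mathcal S$ has recently been shown to contain uncountably many local isomorphism types \cite{Castellano}. As far as we know, however, no group in $\mathcal S$ with a free pro-$p$ open subgroup was known for any $p$ or $n$, with or without an action on a tree.

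The groups in Theorem~\ref{theorem:main} are far from the algebraic groups, and also from the groups to which the method of Tits applies.

\begin{corollary}\label{corollary:main}
Let $G \leq \Aut(T)$ be as in Theorem~\ref{theorem:main}.
\begin{enumerate}[(1)]
\item No open subgroup of $G$ has a faithful continuous linear representation over a local field.
\item No non-trivial element of $G$ fixes a half-tree of $T$ pointwise.
\item Every finitely generated pro-$p$ group is a quotient of a compact open subgroup of $G$.
\end{enumerate}
\end{corollary}

Each of them is nevertheless a Chabauty limit of simple groups of Banks--Elder--Willis type, see Remark~\ref{remark:Chabauty}. They are not $2$-transitive on the ends of $T$, and we do not know whether a boundary-$2$-transitive example exists.

\medskip

The main obstacle is to show that finitely many virtual automorphisms of $F$ can leave no non-trivial closed subgroup invariant. The following statement shows that the most obvious candidates already succeed.

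\begin{theorem}\label{theorem:characteristic}
Let $\Gamma$ be a free group of finite rank $n \geq 3$ and $\Lambda$ be a normal subgroup of prime index $p$. Let $F$ and $V \leq F$ be their pro-$p$ completions. Then the only closed subgroup of $V$ invariant under both $\Aut(\Gamma)$ and $\Aut(\Lambda)$ is the trivial one. In particular, no non-trivial subgroup is characteristic in both $F$ and $V$.
\end{theorem}

Our method works in characteristic zero. The commensurator of $F$ acts on the space $\cH$ of germs of homomorphisms $F \to \Qp$, and an invariant subgroup $N$ gives an invariant subspace, formed by the germs that vanish on $N$. When enough automorphisms are present, the projection onto that subspace is convolution with a distribution on $F$. The support of the distribution is again invariant, and this forces $N$ to be trivial (Proposition~\ref{proposition:criterion}). The argument is in the spirit of the controller subgroups of ideals in group rings \cite{Roseblade}, \cite{Ardakov}. The action of automorphisms on the finite-dimensional pieces of $\cH$ was studied, for discrete free groups, by Grunewald--Lubotzky \cite{GL}.

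To get an action on a tree we need virtual automorphisms that satisfy no unnecessary relation. They are provided by the next result, which is also proved with the help of $\cH$.

\begin{theorem}\label{theorem:free}
Let $V$ be a non-abelian free pro-$p$ group of finite rank and $\cC$ be its abstract commensurator. Let $A_1, \dots, A_k \leq \cC$ contain $V$ with countable index. Then, for a comeagre set of $(\phi_1, \dots, \phi_k)$ in the profinite group $\Aut(V)^k$, the natural homomorphism
$$\phi_1 A_1 \phi_1^{-1} *_V \cdots *_V \phi_k A_k \phi_k^{-1} \longrightarrow \cC$$
is injective.
\end{theorem}

\section{The commensurator of a free pro-\texorpdfstring{$p$}{p} group}

We fix a prime $p$ and a free pro-$p$ group $F$ of finite rank $n \geq 2$. Homomorphisms and cocycles defined on profinite groups are understood to be continuous. For a pro-$p$ group $V$, we write $[V,V]$ for the closed commutator subgroup, $V^{\ab}$ for $V/[V,V]$ and $\Phi(V)$ for the Frattini subgroup.

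We use the following standard facts, see \cite{RZ}. Closed subgroups of $F$ are free pro-$p$, and an open subgroup of index $d$ has rank $1 + d(n-1)$ and trivial centre. An endomorphism of $F$ is invertible as soon as it is invertible on $F/\Phi(F)$. The open characteristic subgroups form a base of identity neighbourhoods. The group $\Aut(F)$ is a metrizable profinite group, and it maps onto $\GL(F^{\ab})$. If $V \leq F$ is open of index $p$, then $F$ has a basis $x, y_1, \dots, y_{n-1}$ with all $y_j$ in $V$, and
\begin{equation}\label{eq:basis}
x^p, \qquad x^i y_j x^{-i} \quad (0 \leq i < p,\ 1 \leq j < n)
\end{equation}
is a basis of $V$. In particular every element of $F \setminus V$ acts on $V/\Phi(V)$ as a non-trivial permutation matrix.

The \textbf{abstract commensurator} $\cC$ of $F$ is the group of isomorphisms between open subgroups of $F$, two of which are identified if they agree on an open subgroup. Since open subgroups of $F$ have trivial centre, $F$ embeds in $\cC$ by conjugation. We give $\cC$ the group topology for which $F$ is a compact open subgroup (see \cite{BEW}). By construction, no non-trivial element of $\cC$ centralizes an open subgroup. For a compact open subgroup $V \leq \cC$, we identify $\Aut(V)$ with the normalizer of $V$ in $\cC$. Topological statements about $\Aut(V)$ always refer to its profinite topology, and not to the one induced from $\cC$.

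A compact open subgroup of $\cC$ is called \textbf{free} if it is a free pro-$p$ group. It is then non-abelian of finite rank and its commensurator is $\cC$, so it can play the role of $F$.

\begin{lemma}\label{lemma:meet}
Let $G \leq \cC$ be open and $M$ be a non-trivial normal subgroup of $G$. Then $M$ meets every open subgroup $W \leq G$ non-trivially.
\end{lemma}

\begin{proof}
Let $1 \neq g \in M$. For all $h$ in some open subgroup we have $[g,h] \in M \cap W$, and these commutators are not all trivial.
\end{proof}

Our main tool is the vector space
$$\cH = \varinjlim_W \Hom(W, \Qp),$$
where $W$ runs over the compact open subgroups of $\cC$. The transition maps are restrictions, and they are injective. The group $\cC$ acts on $\cH$ by $(g\eta)(h) = \eta(g^{-1}hg)$. This representation is \textbf{smooth}, i.e.\ stabilizers of vectors are open, so its restriction to any compact open subgroup $W$ is semisimple. By the transfer, the space of $W$-fixed vectors is
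$$\cH^W = \Hom(W,\Qp),$$
which is finite-dimensional.

For $V$ compact open, set $\cD(V) = \varprojlim \Qp[V/R]$, where $R$ runs over the open normal subgroups of $V$. This algebra acts on $\cH$. Its elements are the finitely additive $\Qp$-valued functions on the clopen subsets of $V$, and we call them \textbf{distributions}. Each distribution has a support, which is a closed subset of $V$. If $W \leq V$ is open, then $\cD(W)$ is the subalgebra of the distributions supported in $W$.

\begin{lemma}\label{lemma:Gaschutz}
Let $V \leq \cC$ be free of rank $m$.
\begin{enumerate}[(1)]
\item For each open normal subgroup $R$ of $V$, the $V$-module $\cH^R$ is isomorphic to $\Qp \oplus \Qp[V/R]^{m-1}$.
\item The algebra $\cD(V)$ acts faithfully on $\cH$.
\item No non-trivial element of $\cC$ acts on $\cH$ as a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the abstract group generated by a basis of $V$. Then $R$ is the pro-$p$ completion of $R \cap \Gamma$, so (1) is Gasch\"utz's description of the relation module \cite{Gaschutz}. Since $m \geq 2$, assertion (2) follows. Suppose that $g \in \cC$ acts as a scalar. For all $h$ in some open subgroup, $[g,h]$ lies in $V$ and acts trivially on $\cH$, hence is trivial by (2). Thus $g = 1$.
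\end{proof}

Given an open normal subgroup $R$ of $V$, let $\Aut(V,R)$ be the open subgroup of $\Aut(V)$ formed by the automorphisms that preserve each coset of $R$. It acts continuously on $\cH^R$ and commutes there with $V$. We denote by $\GL_V(\cH^R)$ the group of invertible elements of $\End_V(\cH^R)$.

\begin{lemma}\label{lemma:open}
Let $V \leq \cC$ be free and $R \leq \Phi(V)$ be an open normal subgroup of $V$. Then every open subgroup of $\Aut(V,R)$ has open image in the $p$-adic group $\GL_V(\cH^R)$.
\end{lemma}

\begin{proof}
An open subgroup is compact and of finite index, so it is enough to treat $\Aut(V,R)$ itself. Set $A = R^{\ab}$ and $d = [V:R]$. Since $\cH^R$ is dual to $A \otimes \Qp$, it suffices to show that $1 + df$ is induced by an element of $\Aut(V,R)$ for every $f \in \End_V(A)$.

View $f$ as a $V$-invariant class in $H^1(R,A)$. Its corestriction is represented by a cocycle $c \colon V \to A$ with $c|_R = df$. Let $(x_j)$ be a basis of $V$, let $r_j \in R$ be a lift of $c(x_j)$, and define $\delta$ by $\delta(x_j) = r_j x_j$. As $R \leq \Phi(V)$, we have $\delta \in \Aut(V,R)$. The map sending $v \in V$ to the class of $\delta(v)v^{-1}$ in $A$ is a cocycle. It agrees with $c$ on the basis, hence everywhere. Restricting to $R$, we see that $\delta$ acts on $A$ as $1 + df$.
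\end{proof}

\section{Compact normal subgroups}

In this section we establish a criterion for a compact normal subgroup to be trivial, and deduce Theorem~\ref{theorem:characteristic}.

Let $V \leq \cC$ be compact open. A subspace $S \subseteq \cH$ is called \textbf{$V$-full} if it is a sum of isotypic components of the $V$-module $\cH$. Equivalently, $S$ is $V$-invariant and $\Hom_V(S, \cH/S) = 0$. For a compact subgroup $N \leq \cC$, we set
$$N^\perp = \{\eta \in \cH \mid \eta \text{ vanishes on an open subgroup of } N\}.$$
This subspace is invariant under the normalizer of $N$. If $N \leq W$ and $\eta \in \cH^W \cap N^\perp$, then $\eta$ vanishes on all of $N$, because $\Qp$ is torsion-free.

\begin{proposition}\label{proposition:criterion}
For $i = 1,2$, let $V_i$ be an open normal subgroup of $F$ and let $F \leq E_i \leq \Aut(V_i)$. Let $N$ be the largest normal subgroup of $G = \langle E_1, E_2 \rangle$ contained in $V_1 \cap V_2$. Suppose that there is a $G$-invariant subspace $S$ which is both $V_1$-full and $V_2$-full, and such that
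$$\cH^F \subseteq S \subseteq N^\perp.$$
Then $N$ is trivial.
\end{proposition}

\begin{proof}
Note that $N$ is closed, being the intersection of the conjugates of $V_1 \cap V_2$. Choose an $F$-invariant complement $S'$ of $S$ in $\cH$, and let $\mathrm{pr}$ be the projection onto $S$ along $S'$. Since $S'$ is $V_i$-invariant and $S$ is $V_i$-full, $S'$ is the sum of the $V_i$-isotypic components not contained in $S$. This has two consequences. First, $S'$ is $E_i$-invariant, so $\mathrm{pr}$ commutes with $G$. Second, $\mathrm{pr}$ is the action of a distribution $e_i \in \cD(V_i)$: the image of $e_i$ in $\Qp[V_i/R]$ is the sum of the primitive central idempotents attached to the representations that occur in $S$.

By Lemma~\ref{lemma:Gaschutz} (2), applied to $F$, we have $e_1 = e_2$. Call this distribution $e$. For $g \in E_i$, the distribution $geg^{-1} \in \cD(V_i)$ also acts as $\mathrm{pr}$, so it equals $e$. Thus the support of $e$ is a subset of $V_1 \cap V_2$ which is invariant under conjugation by $G$. It is therefore contained in $N$.

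Now let $R_0$ be any open normal subgroup of $F$, and set $R = NR_0$. Since $e$ is supported in $R$, it acts on $\cH^R$ as a scalar. This scalar is $1$, because $\cH^R$ contains the non-zero subspace $\cH^F$ of $S$. Hence $\cH^R \subseteq S \subseteq N^\perp$, which means that every homomorphism $R \to \Qp$ vanishes on $N$. As $R^{\ab}$ is a free $\Zp$-module, we get $N \leq [R,R]$. But $N$ and $R$ have the same image in $F/R_0$. That image is then a perfect finite $p$-group, so it is trivial. We have shown that $N \leq R_0$ for all $R_0$, as required.
\end{proof}

The inclusion $\cH^F \subseteq N^\perp$ will come from the next observation.

\begin{lemma}\label{lemma:start}
Let $V_1 \neq V_2$ be open subgroups of index at most $p$ in $F$, and let $E_i \leq \Aut(V_i)$ act irreducibly on $V_i/\Phi(V_i)$. If a closed subgroup $N \leq V_1 \cap V_2$ is normalized by $E_1$ and $E_2$, then $N \leq [F,F]$.
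\end{lemma}

\begin{proof}
Suppose not. Then the image of $N$ in $V_i^{\ab}$ is a non-zero $E_i$-invariant $\Zp$-submodule. By irreducibility and Nakayama's lemma, it equals $p^{k_i} V_i^{\ab}$ for some $k_i \geq 0$. Let $L_i$ be the image of $V_i$ in $F^{\ab}$. The image of $N$ in $F^{\ab}$ is then $p^{k_1}L_1 = p^{k_2}L_2$. Its index is $p^{nk_i}[F:V_i]$ for both values of $i$, and $n \geq 2$, so $k_1 = k_2$. Hence $L_1 = L_2$, which contradicts $V_1 \neq V_2$.
\end{proof}

Let $V \leq \cC$ be free. We say that a group $E$ with $V \leq E \leq \Aut(V)$ is \textbf{mixing on $V$} if it acts irreducibly on $V/\Phi(V)$ and every $E$-invariant subspace of $\cH$ is $V$-full. This property is preserved when $E$ is conjugated by an element of $\Aut(V)$.

\begin{corollary}\label{corollary:mixing}
Let $V \neq V'$ be open subgroups of index $p$ in $F$. Let $E$ and $E'$ contain $F$ and be mixing on $V$ and $V'$ respectively. Then no non-trivial subgroup of $V \cap V'$ is normalized by both $E$ and $E'$.
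\end{corollary}

\begin{proof}
Let $N$ be the largest such subgroup. By Lemma~\ref{lemma:start} we have $\cH^F \subseteq N^\perp$, so Proposition~\ref{proposition:criterion} applies with $S = N^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:characteristic}]
Set $V_1 = F$, $V_2 = V$, $E_1 = \langle F, \Aut(\Gamma) \rangle$ and $E_2 = \langle F, \Aut(\Lambda) \rangle$, and let $N$ be as in Proposition~\ref{proposition:criterion}. A closed subgroup invariant under $\Aut(\Gamma)$ is normal in $F$, so it is enough to prove that $N$ is trivial. Let $S_i$ be the largest $V_i$-full subspace of $N^\perp$. It is $E_i$-invariant, and Lemma~\ref{lemma:start} gives $\cH^F \subseteq S_1$. The space $S_2$ is $F$-invariant and $V$-full, hence $F$-full, so $S_2 \subseteq S_1$. By Proposition~\ref{proposition:criterion}, it remains to show that $S_1 \subseteq S_2$.

Let $\pi$ be a finite-dimensional smooth representation of $F$ over $\Qp$, and let $R \leq V$ be an open normal subgroup of $F$ acting trivially on it. The $V_i$-equivariant maps $\pi^* \to \cH$ correspond to the $V_i$-equivariant homomorphisms $R \to \pi$. By inflation--restriction, these are the restrictions to $R$ of the cocycles $V_i \to \pi$. So we must show the following: if every cocycle $F \to \pi$ vanishes on an open subgroup of $N$, then so does every cocycle $V \to \pi$.

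Let $Z$ be the space of cocycles $V \to \pi$ that vanish on an open subgroup of $N$. Choose the basis $x, y_1, \dots, y_{n-1}$ in $\Gamma$, so that \eqref{eq:basis} is a basis of $\Lambda$. A cocycle on $V$ is determined by its values on this basis, and these can be chosen freely. Fix a member $b$ of the basis. There is an $i$ such that $b$ is different from $x^i y_1 x^{-i}$ and $x^i y_2 x^{-i}$. Let $L \leq \Lambda$ be the abstract group generated by these two elements.

For $w \in L \cap R$, let $\phi_w \in \Aut(\Lambda)$ send $b$ to $wb$ and fix the rest of the basis. It preserves $N$ and each coset of $R$ in $V$, so $c \circ \phi_w - c \in Z$ whenever $c \in Z$. This cocycle takes the value $c(w)$ at $b$ and vanishes on the rest of the basis. Since $b$ is arbitrary, it suffices to prove that the vectors $c(w)$, for $c \in Z$ and $w \in L \cap R$, span $\pi$.

They span an $L$-submodule. Let $\pi'$ be the quotient. The two generators of $L$ are part of a basis of $F$, so every cocycle $L \to \pi$ extends to $F$, and is thus the restriction of an element of $Z$. Every cocycle $L \to \pi'$ lifts to $\pi$, hence vanishes on $L \cap R$. It then comes from a finite group, and so it is a coboundary. Comparing dimensions gives $2 \dim \pi' \leq \dim \pi'$, i.e.\ $\pi' = 0$.
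\end{proof}

\section{Generic amalgams}

\subsection{Absence of relations}

We now prove Theorem~\ref{theorem:free}. The idea is that a relation which survives all small perturbations forces a certain product of determinants to be a root of unity. The following lemma will allow us to rule this out.

\begin{lemma}\label{lemma:separate}
Let $V \leq \cC$ be free. Let $u_0, \dots, u_l \in \cC$, with $l \geq 1$, be such that $u_jV \neq u_1V$ for all $j \neq 1$, and let $\varepsilon_0, \dots, \varepsilon_l$ be integers with $\varepsilon_1 \neq 0$. Then there are a compact open subgroup $W \leq \cC$ and an irreducible smooth representation $\pi$ of $V$ over $\Qp$ such that the groups $W_j = u_j^{-1} W u_j$ are contained in $V$ and
$$\sum_{j=0}^l \varepsilon_j \dim \pi^{W_j} \neq 0.$$
\end{lemma}

\begin{proof}
The set $\Omega = \bigcup_{j \neq 1} u_1^{-1}u_jV$ is compact and does not contain the identity.

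\begin{claim}\label{claim:eigen}
Some non-zero $\eta \in \cH$ is not an eigenvector of any element of $\Omega$.
\end{claim}

\begin{claimproof}
Suppose the contrary, and let $R$ be an open normal subgroup of $V$. The elements of $\Omega$ induce only finitely many linear maps $\cH^R \to \cH$, and each of these has finitely many eigenspaces in $\cH^R$. A vector space over $\Qp$ is not a finite union of proper subspaces, so the set $\Omega_R$ of elements of $\Omega$ acting on $\cH^R$ as a scalar is non-empty. It is compact, and it decreases with $R$. An element of $\bigcap_R \Omega_R$ acts on $\cH$ as a scalar, which contradicts Lemma~\ref{lemma:Gaschutz} (3).
\end{claimproof}

Choose an open normal subgroup $R$ of $V$ with $\eta \in \cH^R$, and set $W' = \bigcap_j u_j R u_j^{-1}$. The germs $u_j v \eta$, for $0 \leq j \leq l$ and $v \in V$, form a finite set of linear forms on $(W')^{\ab} \otimes \Qp$. By Claim~\ref{claim:eigen}, those with $j \neq 1$ are not proportional to $u_1\eta$. We can therefore find $h \in W'$ with $(u_1\eta)(h) = 0$ and $(u_jv\eta)(h) \neq 0$ for all $j \neq 1$ and $v \in V$. In particular $h \neq 1$. In terms of the elements $h_j = u_j^{-1}hu_j$ of $R$, this reads
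$$\eta(h_1) = 0 \qquad \text{and} \qquad \eta(v^{-1}h_jv) \neq 0 \quad (j \neq 1,\ v \in V).$$
An equality $h_1 = v^{-1}h_j^{\lambda}v$ with $j \neq 1$ and $\lambda \in \Zp$ would give $\lambda = 0$, hence $h = 1$. So the $V$-conjugacy class of $h_1$ is disjoint from $\overline{\langle h_j \rangle}$ for all $j \neq 1$.

That class is compact, and $\overline{\langle h \rangle}$ is the intersection of the open subgroups of $W'$ containing $h$. Hence there is such an open subgroup $W$ for which the class of $h_1$ misses $W_j$ for all $j \neq 1$. Thus $h_1$ has a fixed point on $V/W_j$ if and only if $j = 1$. It follows that the virtual representation $\sum_j \varepsilon_j \Qp[V/W_j]$ has non-zero character at $h_1$. Some irreducible $\pi$ then occurs in it with non-zero multiplicity, and Frobenius reciprocity concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:free}]
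Choose a set $X_i$ of representatives for the non-trivial left cosets of $V$ in $A_i$. A \textbf{word} is a sequence $w = ((i_1,a_1), \dots, (i_l,a_l))$ with $l \geq 1$, $a_j \in X_{i_j}$ and $i_j \neq i_{j+1}$. For $\phi = (\phi_1, \dots, \phi_k) \in \Aut(V)^k$, set
$$w(\phi) = g_1 \cdots g_l, \qquad \text{where } g_j = \phi_{i_j} a_j \phi_{i_j}^{-1},$$
and let $Z_w = \{\phi \mid w(\phi) \in V\}$. By the normal form theorem for amalgams \cite[\S I.1.2]{Serre}, the homomorphism in the statement is injective as soon as $\phi$ lies in no $Z_w$. There are countably many words, so it suffices to show that each $Z_w$ is closed and has empty interior.

Given $a \in \cC$ and an open characteristic subgroup $R$ of $V$, there is another one, say $R'$, with $aR'a^{-1} \leq R$. The same inclusion then holds for every $\Aut(V)$-conjugate of $a$. Applying this to each letter, we find an open subgroup $U \leq V$ such that $(\phi,h) \mapsto w(\phi)hw(\phi)^{-1}$ is a continuous map $\Aut(V)^k \times U \to V$. Now $\phi$ belongs to $Z_w$ if and only if there is $v \in V$ with $w(\phi)hw(\phi)^{-1} = vhv^{-1}$ for all $h \in U$. Since $V$ is compact, $Z_w$ is closed.

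We prove by induction on $l$ that $Z_w$ has empty interior. If $l = 1$ it is empty. Let $l \geq 2$ and suppose that the interior is not empty. By induction, it contains a point $\phi$ for which $g_2 \cdots g_j \notin V$ whenever $2 \leq j \leq l$. Set $u_0 = 1$ and $u_j = g_1 \cdots g_j$, so that $u_jV \neq u_1V$ for all $j \neq 1$. For $\delta \in \Aut(V)$, let $\phi^\delta$ be obtained from $\phi$ by replacing $\phi_{i_1}$ with $\delta\phi_{i_1}$. Then
$$w(\phi^\delta) = \delta^{\varepsilon_0} g_1 \delta^{\varepsilon_1} g_2 \cdots g_l \delta^{\varepsilon_l},$$
where the $\varepsilon_j \in \{-1,0,1\}$ do not depend on $\delta$, and $\varepsilon_1 = -1$. Let $W$, $W_j$ and $\pi$ be given by Lemma~\ref{lemma:separate}. Choose an open normal subgroup $R \leq \Phi(V)$ of $V$ which is contained in every $W_j$ and acts trivially on $\pi$.

The group $\Aut(V,R)$ normalizes each $W_j$, so we may define a homomorphism
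$$\Delta \colon \Aut(V,R) \to \Qp^\times, \qquad \Delta(\delta) = \prod_{j=0}^l \det\big(\delta|_{\cH^{W_j}}\big)^{\varepsilon_j}.$$
Since $g_j$ maps $\cH^{W_j}$ onto $\cH^{W_{j-1}}$, the element $w(\phi)^{-1}w(\phi^\delta)$ preserves $\cH^{W_l}$, and its determinant on that space is $\Delta(\delta)$. For $\delta$ in a suitable open subgroup of $\Aut(V,R)$ we have $\phi^\delta \in Z_w$. The element $w(\phi)^{-1}w(\phi^\delta)$ then lies in $V$, so it acts with finite order on $\cH^{W_l} \subseteq \cH^R$. Thus $\Delta$ takes its values in the roots of unity on a subgroup of finite index, hence everywhere.

On the other hand, for $s \geq 2$ large enough, Lemma~\ref{lemma:open} provides $\delta \in \Aut(V,R)$ acting as $1 + p^s$ on the $\pi$-isotypic component of $\cH^R$ and trivially on the other components. Let $\mu$ be the multiplicity of $\pi$ in $\cH^R$, which is positive by Lemma~\ref{lemma:Gaschutz} (1). Then
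$$\Delta(\delta) = (1+p^s)^{\mu \sum_j \varepsilon_j \dim \pi^{W_j}},$$
and this is not a root of unity. We have reached a contradiction.
\end{proof}

\begin{corollary}\label{corollary:glue}
Let $V \leq \cC$ be free, and let $A, B \leq \cC$ contain $V$ with countable index. Every open subgroup of $\Aut(V)$ contains an element $\phi$ such that $\langle A, \phi B \phi^{-1} \rangle = A *_V \phi B \phi^{-1}$.
\end{corollary}

\begin{proof}
Take $\phi_1, \phi_2$ in that open subgroup as in Theorem~\ref{theorem:free}, and set $\phi = \phi_1^{-1}\phi_2$.
\end{proof}

\subsection{Absence of invariant subspaces}

The automorphism groups appearing in Theorem~\ref{theorem:characteristic} cannot be part of a group that acts properly on a tree. We replace them with groups generated by generic conjugates of $F$.

\begin{proposition}\label{proposition:generic}
Let $V$ be an open subgroup of index $p$ in $F$ and let $k \geq 3$. For a comeagre set of $(\phi_1, \dots, \phi_k) \in \Aut(V)^k$, every subspace of $\cH$ invariant under all the groups $\phi_i F \phi_i^{-1}$ is $V$-full.
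\end{proposition}

\begin{proof}
A $V$-invariant subspace $S$ is $V$-full if and only if $S \cap \cH^R$ is $V$-full for every open characteristic subgroup $R \leq \Phi(V)$ of $V$. Fix such an $R$, and note that $\Aut(V)$ acts continuously on $\cH^R$. Let $B$ be the set of $\phi \in \Aut(V)^k$ such that some subspace of $\cH^R$ is invariant under all the groups $F_i = \phi_iF\phi_i^{-1}$ without being $V$-full. It suffices to show that $B$ is closed and has empty interior.

The $V$-submodules of $\cH^R$ form a compact subset of a union of $p$-adic Grassmannians, and their character is locally constant on it. Those that are not $V$-full therefore form a compact set, and it follows that $B$ is closed.

Fix now $\phi \in \Aut(V)^k$. We work over an algebraic closure $K$ of $\Qp$. Set $M = K \otimes \cH^R$ and let $\mathbf L = \GL_V(M)$, which is a product of general linear groups over $K$. The $V$-submodules of $M$ fall into finitely many $\mathbf L$-orbits. The orbit $Y$ of a submodule $S$ is a product of Grassmannians, of dimension
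$$D = \dim \Hom_V(S, M/S).$$
We are concerned with the orbits for which $D > 0$. Fix one of them, and let $Z_i \subseteq Y$ be the closed subvariety of the $F_i$-invariant subspaces.

\begin{claim}\label{claim:half}
We have $\dim Z_i \leq D/2$.
\end{claim}

\begin{claimproof}
The variety $Z_i$ is a finite union of orbits of $\GL_{F_i}(M)$, and the orbit of $S \in Z_i$ has dimension $D' = \dim \Hom_{F_i}(S,M/S)$. Let $\chi$ be the character of the finite group $F_i/R$ on $S$, whose values we regard as complex numbers. By Lemma~\ref{lemma:Gaschutz} (1), applied to $F_i$, the character of $M$ takes the value $1$ at every non-trivial element of $F_i/R$. Writing $D$ and $D'$ as scalar products of characters, we get
$$pD' - D = \frac{1}{|V/R|} \sum_{g \in (F_i/R) \setminus (V/R)} \overline{\chi(g)}\,\big(1 - \chi(g)\big) \leq \frac{p-1}{4},$$
because $\mathrm{Re}(z) - |z|^2 \leq 1/4$ for every complex number $z$. Hence $2D' < D + 1/2$, and $2D' \leq D$ since both are integers.
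\end{claimproof}

We conclude with the usual dimension count for general translates (compare \cite{Kleiman}). Consider the variety
$$I = \{(S, g_1, \dots, g_k) \in Y \times \mathbf L^k \mid S \in g_iZ_i \text{ for all } i\}.$$
Since $\mathbf L$ is transitive on $Y$, Claim~\ref{claim:half} shows that the fibres of $I \to Y$ have dimension at most $k(\dim \mathbf L - D/2)$. As $k \geq 3$ and $D > 0$, we obtain $\dim I < \dim \mathbf L^k$. So $\bigcap_i g_iZ_i$ is empty for all $(g_i)$ in a dense Zariski open subset of $\mathbf L^k$, and we may use the same subset for all orbits $Y$ of positive dimension.

By Lemma~\ref{lemma:open}, every open subgroup of $\Aut(V,R)$ has Zariski dense image in $\mathbf L$. We can thus find $\delta_1, \dots, \delta_k \in \Aut(V,R)$, arbitrarily close to the identity, such that $\bigcap_i \delta_iZ_i$ is empty for all those orbits. The subspaces in $Y$ invariant under $\delta_iF_i\delta_i^{-1}$ are exactly the points of $\delta_iZ_i$. Hence $(\delta_1\phi_1, \dots, \delta_k\phi_k) \notin B$, and $B$ has empty interior.
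\end{proof}

\section{Trees}

\subsection{Two building blocks}

The first block is a mixing amalgam of copies of $F$. In order to distinguish isomorphism classes later, we keep track of an invariant. For an open subgroup $G \leq \cC$, let $\Tr(G) \subseteq \Qp$ be the set of traces of the elements $g \in G$ on the spaces $\Hom(W,\Qp)$, where $W$ runs over the compact open subgroups of $G$ normalized by $g$. It depends only on the topological group $G$. If $G$ is second countable, then $\Tr(G)$ is countable: there are countably many $W$, and each of them has countable index and acts trivially on $\Hom(W,\Qp)$.

\begin{lemma}\label{lemma:E}
Let $V$ be an open subgroup of index $p$ in $F$, let $k = |\GL(V/\Phi(V))|$ and let $Q \subset \Qp$ be countable. There are $\Aut(V)$-conjugates $F_1 = F, F_2, \dots, F_k$ of $F$ such that the group $E = \langle F_1, \dots, F_k \rangle$ has the following properties.
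\begin{enumerate}[(1)]
\item $E = F_1 *_V \cdots *_V F_k$.
\item $E$ is mixing on $V$.
\item $\Tr(E) \not\subseteq Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The three properties are invariant under conjugation by $\Aut(V)$, so we may drop the requirement $F_1 = F$ and take $F_i = \phi_iF\phi_i^{-1}$ with $\phi \in \Aut(V)^k$. The tuples $\phi$ whose entries represent all the elements of $\GL(V/\Phi(V))$ form a non-empty open set. For such a tuple, the image of $E$ in $\GL(V/\Phi(V))$ is a non-central normal subgroup. Since $V$ has rank at least $3$, this image contains $\SL(V/\Phi(V))$, so it is irreducible. By Theorem~\ref{theorem:free} and Proposition~\ref{proposition:generic}, properties (1) and (2) hold on a comeagre subset of that open set.

Let $\sigma \in \GL(\cH^V)$ be the image of an element of $F \setminus V$. It is not a scalar, so the differences of its conjugates span the space of traceless matrices. The regular function $(g_1,g_2) \mapsto \tr(g_1\sigma g_1^{-1} g_2 \sigma g_2^{-1})$ on $\GL(\cH^V)^2$ is therefore not constant, and its fibres are nowhere dense. The map $\Aut(V) \to \GL(\cH^V)$ is continuous and open, so (3) also holds for a comeagre set of $\phi$. We conclude by Baire's theorem.
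\end{proof}

The group $E$ maps onto a free product of cyclic groups of order $p$. The second block serves to destroy such quotients.

\begin{lemma}\label{lemma:P}
Suppose that $n \geq 6$ and let $V$ be an open subgroup of index $p$ in $F$. There is a group $F \leq P \leq \cC$ with $[P:F] = 60^p$ such that the normal closure of $V$ in $P$ is $P$.
\end{lemma}

\begin{proof}
Choose a basis $x, y_1, \dots, y_{n-1}$ of $F$ all of whose members except $y_1$ lie in $V$. Let $R$ be the open subgroup of index $p$ containing all the $y_j$, with its basis \eqref{eq:basis}. Embed $A = \Alt(5)^p$ in $\Aut(R)$ by letting the $i$-th factor, for $0 \leq i < p$, permute the five elements $x^iy_1x^{-i}, \dots, x^iy_5x^{-i}$ and fix the rest of the basis. Since $A$ fixes $x^p$, it acts on $x^iy_jx^{-i}$ through the factor of index $i \bmod p$ for every $i \in \Z$. Hence $x$ normalizes $A$ and permutes its factors cyclically.

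Set $P = \langle F, A \rangle$. Looking at the action on $R^{\ab}$, we see that $P/R \cong \Alt(5) \wr \Z/p\Z$. The normal closure of $V$ in $P$ contains $y_2$, hence its conjugate $y_1$, hence $F$. It is then all of $P$, because the wreath product is normally generated by $\Z/p\Z$.
\end{proof}

\subsection{Construction of the simple groups}

We call a subgroup of $\cC$ \textbf{arboreal} if it is the fundamental group of a finite tree of groups whose vertex and edge groups are compact open subgroups of $\cC$, the edge maps being inclusions. Its vertex groups then have countable index in it. The amalgam of two arboreal groups along a compact open subgroup, contained in a vertex group of each, is again arboreal provided that it embeds in $\cC$.

\begin{proposition}\label{proposition:simple}
For every countable set $Q \subset \Qp$, there is an abstractly simple arboreal group $G \leq \cC$ having $F$ as a vertex group, and such that $\Tr(G) \not\subseteq Q$. Its Bass--Serre tree has no vertex of degree~$1$ and depends, up to isomorphism, only on $p$ and $n$.
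\end{proposition}

\begin{proof}
Assume first that $n \geq 6$. Let $V \neq V'$ be open subgroups of index $p$ in $F$. Lemma~\ref{lemma:E} yields groups
$$E = F *_V F_2 *_V \cdots *_V F_k \qquad \text{and} \qquad E' = F *_{V'} F'_2 *_{V'} \cdots *_{V'} F'_k,$$
which are mixing on $V$ and $V'$ respectively, with $\Tr(E) \not\subseteq Q$. By Corollary~\ref{corollary:glue}, after conjugating $E'$ by an automorphism of $F$ that preserves $V'$, we have $\langle E,E' \rangle = E *_F E'$.

For $2 \leq i \leq k$, let $P_i \geq F_i$ and $P'_i \geq F'_i$ be given by Lemma~\ref{lemma:P}, applied to the pairs $(F_i,V)$ and $(F'_i,V')$. We adjoin these groups one at a time. Before adjoining $P_i$, we conjugate it by an automorphism of $F_i$ that preserves $V$. This does not affect the conclusion of Lemma~\ref{lemma:P}. By Corollary~\ref{corollary:glue}, it can be done in such a way that $P_i$ and the group built so far generate their amalgam over $F_i$. We treat $P'_i$ in the same way. The outcome is an arboreal group
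$$G = \langle F, P_2, \dots, P_k, P'_2, \dots, P'_k \rangle$$
containing $E$ and $E'$. In particular $\Tr(G) \not\subseteq Q$.

Let $M$ be a non-trivial normal subgroup of $G$, not assumed closed. By Lemma~\ref{lemma:meet}, $M \cap F$ is non-trivial. If it were contained in $V \cap V'$, it would coincide with both $M \cap V$ and $M \cap V'$. It would then be normalized by $E$ and $E'$, contradicting Corollary~\ref{corollary:mixing}. Since $V$ and $V'$ play the same role in the rest of the argument, we may assume that there is $g \in (M \cap F) \setminus V$.

The element $g$ acts non-trivially on $V/\Phi(V)$, so $M \cap V$ contains a commutator $[g,v]$ that is not in $\Phi(V)$. As $E$ is irreducible on $V/\Phi(V)$, we deduce that $M \cap V$ is dense in $V$. Hence $M \cap F$ is dense in $F$, and it contains a basis $g_1, \dots, g_n$ of $F$. Every element of $[F,F]$ has the form $[h_1,g_1] \cdots [h_n,g_n]$ with $h_j \in F$ (see the proof of \cite[Proposition~1.19]{DDMS}), so
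$$[V,V] \leq [F,F] \leq M \cap V.$$
The image of $[F,F]$ in $V^{\ab}$ is a $\Zp$-submodule which is not contained in $pV^{\ab}$. By irreducibility and Nakayama's lemma, the sum of its $E$-conjugates is $V^{\ab}$. Thus $M$ contains $V$, and therefore also $F$ and $V'$. By Lemma~\ref{lemma:P} it contains all the $P_i$ and $P'_i$, so $M = G$.

For $n < 6$ we use descending induction on $n$. Let again $V \neq V'$ be open subgroups of index $p$ in $F$. Their rank is larger than $n$, so they are vertex groups of abstractly simple arboreal groups $G_1$ and $G_2$, with $\Tr(G_1) \not\subseteq Q$. Applying Corollary~\ref{corollary:glue} twice, we may conjugate $G_1$ and $G_2$ so that
$$G = \langle G_1, F, G_2 \rangle = G_1 *_V F *_{V'} G_2.$$
This group is arboreal, and $\Tr(G) \supseteq \Tr(G_1)$. By Lemma~\ref{lemma:meet}, a non-trivial normal subgroup of $G$ meets $G_1$ and $G_2$ non-trivially. It thus contains both of them, as well as $F = VV'$. Hence $G$ is abstractly simple.

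In all cases, the underlying finite tree and the indices of the edge groups in the vertex groups are determined by $p$ and $n$, and so is the Bass--Serre tree. The terminal vertices of the finite tree carry groups from Lemma~\ref{lemma:P}, in which the edge group has index $60^p$. So the Bass--Serre tree has no vertex of degree $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $G$ be given by Proposition~\ref{proposition:simple} and let $T$ be its Bass--Serre tree \cite[\S I.4.5]{Serre}. The edge groups have finite index in the vertex groups, so $T$ is locally finite. The action of $G$ is cocompact, and it is continuous and proper because the vertex stabilizers are compact and open. It is faithful because $G$ is simple. Hence $G$ is isomorphic to a closed subgroup of $\Aut(T)$ satisfying (1), (2) and (3).

Suppose that these subgroups fall into countably many isomorphism classes. Then the union $Q$ of their sets $\Tr(G)$ is countable, and applying Proposition~\ref{proposition:simple} to $Q$ gives a contradiction.
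\end{proof}

\subsection{Comparison with the known simple groups}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
Barnea and Larsen \cite{BL} proved that a non-abelian free pro-$p$ group has no faithful continuous linear representation over a local field, which gives (1). Assertion (3) holds because $F$ has open subgroups of arbitrarily large rank.

To prove (2), let $Y$ and $Y'$ be the two half-trees determined by an edge, let $A$ and $A'$ be their pointwise stabilizers in $G$, and suppose that $A$ is non-trivial. By \cite[Lemma~5.10]{CR}, the group $G$ fixes no end and preserves no proper subtree. Moreover $T$ is not a line, since $G$ is not discrete. It is then classical that $G$ contains a hyperbolic element $g$ whose axis lies in $Y$. We have $gY' \subseteq Y$, i.e.\ $Y' \subseteq gY$, so $A'$ contains $gAg^{-1}$ and is non-trivial as well.

The closed groups $A$ and $A'$ are normal in the pointwise stabilizer of the edge, they commute, and they intersect trivially. By Lemma~\ref{lemma:meet}, both meet $F$ non-trivially. (The lemma applies to any $G$ as in the theorem: being simple, $G$ embeds in $\cC$ by conjugation.) Hence $F$ contains a copy of $\Zp^2$. This is impossible, since closed subgroups of $F$ are free pro-$p$.
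\end{proof}

\begin{remark}\label{remark:Chabauty}
Let $G$ be as in Theorem~\ref{theorem:main}, and let $G_k$ be the subgroup of its $k$-closure generated by the pointwise stabilizers of the $(k-1)$-balls around edges. By \cite[Proposition~5.12]{CR} and its proof, the groups $G_k$ are abstractly simple and converge to $G$ in the Chabauty topology. They have non-trivial elements fixing a half-tree \cite{Banks}, so the argument above shows that none of them is locally isomorphic to $G$. Thus a limit of simple groups of Banks--Elder--Willis type can be a simple group with an entirely different local structure. By \cite[\S5.4]{CR}, the groups $G_k$ do inherit from $G$ an open torsion-free pro-$p$ subgroup once $k$ is large.
\end{remark}

\end{document}
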